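\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Po}{\mathbb{P}^{\circ}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Bubbles between longest increasing subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how much the longest increasing subsequences of one uniform random permutation of size $N$ can differ from each other.
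They are known to share a scaling limit, so that their $k$-th terms occupy positions $o(N^{5/6})$ apart.
We prove that the largest such distance is $N^{3/4+o(1)}$, and that the longest stretch along which two of them are disjoint has $N^{3/8+o(1)}$ terms.
We also find the exponent for the number of such stretches at every polynomial length.
As a consequence, for a typical permutation, the overlap of two uniformly chosen longest increasing subsequences is concentrated.
\end{abstract}

\section{Introduction}

\subsection{Longest increasing subsequences}

Let $\sigma$ be a uniform random permutation of $\{1,\dots,N\}$.
An increasing subsequence is a sequence of positions $i_1<\dots<i_k$ such that $\sigma(i_1)<\dots<\sigma(i_k)$.
Let $L$ be the largest possible value of $k$, and let $\cI$ be the set of increasing subsequences with $L$ terms.
The study of $L$ is known as Ulam's problem.
Baik, Deift and Johansson \cite{BDJ} proved that $(L-2\sqrt N)/N^{1/6}$ converges in law to the GUE Tracy--Widom distribution.
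Romik's book \cite{Romik} gives an account of the subject.

The set $\cI$ usually has many elements, and we are interested in how different they can be.
A first measure of this is the diameter
\[
D_N=\max_{i,j\in\cI}\ \max_{1\le k\le L}|i_k-j_k|.
\]
For a second one, call a rank $k\in\{1,\dots,L\}$ \emph{pinned} if $i_k$ is the same for all $i\in\cI$.
A \emph{bubble} is a maximal non-empty run of consecutive ranks that are not pinned.
Its \emph{length} is the number of ranks in it.
We set
\[
\cN(r)=\text{number of bubbles of length at least }r,
\qquad
B_N=\text{largest length of a bubble},
\]
with $B_N=0$ if there is no bubble.

If $i,j\in\cI$ and $i_k<j_k$, then $\sigma(i_k)>\sigma(j_k)$, since otherwise $(i_1,\dots,i_k,j_k,\dots,j_L)$ would be increasing.
It follows that $\cI$ is closed under termwise minimum and maximum.
So $\cI$ has a leftmost and a rightmost element, and a rank is pinned exactly when these two agree there.
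In particular, $B_N$ is the length of the longest stretch along which two elements of $\cI$ are disjoint.

\subsection{Further notations}

For non-negative random variables $X_N$, we say that $X_N=N^{\beta+o(1)}$ with high probability if
\[
\P\big[N^{\beta-\delta}\le X_N\le N^{\beta+\delta}\big]\to1\quad\text{for every }\delta>0.
\]
The coordinates of $p=(p_1,p_2)\in\R^2$ are called its abscissa and its height.
Rectangles are closed and have sides parallel to the axes.
The number of elements of a finite set or sequence $A$ is $|A|$.

\subsection{Main results}

The first theorem determines the exponents of $D_N$ and $B_N$.

\begin{theorem}\label{t:max}
With high probability:
\begin{enumerate}
\item $D_N=N^{3/4+o(1)}$;
\item $B_N=N^{3/8+o(1)}$.
\end{enumerate}
\end{theorem}

The second theorem describes the bubbles of every polynomial length, on both sides of $N^{3/8}$.

\begin{theorem}\label{t:count}
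Fix $\alpha\in(0,1/2)$.
\begin{enumerate}
\item If $\alpha<3/8$, then $\cN(N^\alpha)=N^{1/2-4\alpha/3+o(1)}$ with high probability.
\item If $\alpha\ge3/8$, then $\P[B_N\ge N^\alpha]=N^{1/2-4\alpha/3+o(1)}$.
\end{enumerate}
\end{theorem}

Given $\sigma$, choose two elements of $\cI$ independently and uniformly.
Their overlap $q$ is their number of common terms divided by $L$.

\begin{corollary}\label{c:overlap}
We have $\E[\Var(q\mid\sigma)]\le N^{-1/6+o(1)}$.
\end{corollary}

\subsection{Comments}

\paragraph{Earlier bounds.}
Johansson \cite{Johansson} found the transversal exponent of the model.
In our units, longest increasing subsequences deviate from the diagonal by $N^{5/6+o(1)}$.
Dauvergne and Vir\'ag \cite{DV} identified their scaling limit and showed that all elements of $\cI$ converge to the same curve.
This gives $D_N=o(N^{5/6})$ in probability, but the limit does not show the scale on which they differ.
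We know of no earlier determination of this scale, or of a polynomial lower bound on $B_N$.

\paragraph{Comments on Corollary \ref{c:overlap}.}
Krabbe, Schawe and Hartmann \cite{KSH} concluded from simulations with $N\le8192$ that Ulam's problem exhibits replica symmetry breaking.
Corollary \ref{c:overlap} rules this out at zero temperature: for a typical $\sigma$, the law of the overlap is asymptotically a point mass.
Their simulations use the Jaccard overlap, which equals $q/(2-q)$ on $\cI$, and are run at low positive temperature.
We prove nothing at positive temperature, and we do not prove that the location of the point mass is deterministic.
Theorem \ref{t:count} does suggest that finite-size effects are strong.
As $\alpha\uparrow1/2$, the exponent in Item 2 tends only to $-1/6$.

\paragraph{Comments on the exponents.}
Represent $\sigma$ by $N$ uniform points in a square of side $n=\sqrt N$.
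Along a horizontal line, the length of the best increasing chain through a given location behaves like a random walk.
Such a walk attains its maximum at two places a distance $w$ apart with probability about $w^{-1/2}$.
A bubble of width $w$ should extend over a range of heights of about $w^{3/2}$.
One thus expects $n/w^2$ bubbles of this width, and the largest bubble should have width $n^{1/2}$ and length $n^{3/4}$.

\paragraph{Comments on the proofs.}
We need to control exact ties, which are invisible in a scaling limit.
Our main tool is a modification that raises the profile along a line by exactly one unit on a chosen interval (Lemma \ref{l:move}).
About $\sqrt w$ such steps can be made in a window of width $w$ at bounded cost in probability.
Raising the highest peak destroys a tie, and this gives the upper bounds.
Raising a secondary peak creates a tie.
To get lower bounds that hold with high probability, we do not prove that different lines are nearly independent.
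We show instead that the modification creates no tie far above the line.
The line can then be recovered from the modified configuration, up to a controlled number of choices, and we sum over the lines.

\paragraph{Open question.}
Do $D_N/N^{3/4}$ and $B_N/N^{3/8}$ converge in law?

\paragraph{Related results.}
The closest work is that of Ganguly and Hammond \cite{GH} on Brownian last-passage percolation.
Geodesics are unique there, and they show that near ties (``twin peaks'') and competitive slender excursions from the geodesic are rare.
See also Bhatia \cite{Bhatia}.
Proposition \ref{p:near} and Lemma \ref{l:slender} are analogues of these two statements.
Basu, Sidoravicius and Sly \cite{BSS} constructed almost optimal alternatives to the geodesic on many scales in the Poisson model.
From them we take the use of the Harris inequality conditionally on the geodesic.

Lemma \ref{l:regular} is a weak form of the modulus of continuity studied by Hammond and Sarkar \cite{HS}, and Lemma \ref{l:increments} uses the local comparison method of Cator and Pimentel \cite{CP}.
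The monotonicity behind Lemma \ref{l:move} is a one-sided form of the Gibbs property of non-intersecting line ensembles \cite{PS,CH}.
The device of turning a near tie into an exact tie by a modification is used by Durieu, Gou\'er\'e and Jacquet \cite{DGJ}, who obtain polynomial lower bounds on the probability of two disjoint geodesics in first-passage percolation.

For longest common subsequences, the distance between the extremal optimal alignments was studied by Lember, Matzinger and Vollmer \cite{LMV}.
They prove a logarithmic bound for related sequences and observe much larger distances in simulations of independent ones.

\section{Proof of the upper bounds in Theorems \ref{t:max} and \ref{t:count}}

\subsection{Some preliminary results}

\paragraph{The planar model.}
Set $n=\sqrt N$ and let $\Pi$ consist of $N$ independent uniform points of $[0,n]^2$.
Reading their heights from left to right gives $\sigma$.
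A \emph{chain} is a sequence of points of $\Pi$ that increases in both coordinates.
For a rectangle $Q$, let $L(Q)$ be the largest size of a chain in $Q$, so that $L=L([0,n]^2)$.
A \emph{geodesic} is a chain of size $L$ in the square.
The leftmost and rightmost geodesics are $\gamma^-$ and $\gamma^+$.

Given a chain $\pi$ in the square, join $(0,0)$, the points of $\pi$ and $(n,n)$ by line segments.
We write $\pi(t)$ for the abscissa of this curve at height $t$.
A bubble lies between two points shared by all geodesics, where the corners count as such points.
The open interval between their heights is the \emph{span} of the bubble, and the length of this interval is its \emph{duration}.
The geodesics $\gamma^-$ and $\gamma^+$ have no common point whose height lies in a span.

\paragraph{Conventions.}
We fix $\epsilon\in(0,10^{-3})$ and set $K=\lceil n^\epsilon\rceil$.
The positive constants $c,C$ depend at most on $\epsilon$ and may change from line to line.
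All statements are meant for $n$ large enough, uniformly in their other parameters.
The powers of $K$ are not optimized, since $\epsilon$ will be taken arbitrarily small.

Under $\Po$, the set $\Pi$ is instead a Poisson process of intensity one on $\R^2$.
Geodesics and $L$ still refer to the square.
An event that depends on $\Pi\cap[0,n]^2$ is \emph{overwhelming} if it fails with $\Po$-probability $O(n^{-20})$.
The square contains exactly $N$ points with $\Po$-probability at least $c/n$.
Hence an overwhelming event fails with $\P$-probability $O(n^{-19})$.

\paragraph{Lengths and geodesics.}
We use two known estimates for a rectangle $Q$ of area $s^2$:
\begin{align}
\Po\big[|L(Q)-2s|\ge\theta s^{1/3}\big]&\le Ce^{-c\theta} &&\text{for } s\ge1,\ \theta\ge0,\label{e:tail}\\
\E^\circ[L(Q)]&\le 2s-cs^{1/3} &&\text{for $s$ large}.\label{e:mean}
\end{align}
The first is a weak form of the moderate deviation bounds of \cite{LM,LMR}; see \cite[Section 1.2]{BSS}.
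The second follows from \cite{BDJ} and \eqref{e:tail}, because the GUE Tracy--Widom law has negative mean.
We also use the elementary bounds
\begin{equation}\label{e:amgm}
a+b-\frac{(a-b)^2}{b}\le2\sqrt{ab}\le a+b\qquad(a\ge0,\ b>0).
\end{equation}
The four lemmas of this subsection are proved in the appendices.

\begin{lemma}\label{l:rect}
With $\Po$-probability at least $1-e^{-cK}$, every rectangle $Q\subset[-n,2n]^2$ with sides $a$ and $b$ satisfies
\begin{equation}\label{e:rect}
|L(Q)-2\sqrt{ab}|\le K(1+a+b)^{1/3}.
\end{equation}
\end{lemma}

Let $\Omega$ be the overwhelming event that \eqref{e:rect} holds for all $Q\subset[0,n]^2$.

\begin{lemma}\label{l:regular}
On $\Omega$, the following holds for every geodesic $\gamma$ and all $0\le s\le t\le n$.
\begin{enumerate}
\item If $\ell\ge\max(t-s,K^3)$, then $|\gamma(t)-\gamma(s)-(t-s)|\le K\ell^{2/3}$.
\item If $t-s\ge K^6$, then $\gamma(t)-\gamma(s)\ge(t-s)/2$, and the number of points of $\gamma$ with height in $(s,t)$ is between $t-s$ and $3(t-s)$.
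\end{enumerate}
\end{lemma}

We note three consequences, valid on $\Omega$.
First, $|\gamma(t)-t|\le Kn^{2/3}$ for every geodesic $\gamma$.
Second, consecutive points of a geodesic, corners included, differ by at most $K^6$ in height and $2K^6$ in abscissa.
Third, a bubble of duration at least $K^6$, or of length more than $3K^6$, satisfies
\begin{equation}\label{e:duration}
\text{duration}\le\text{length}\le3\times\text{duration}.
\end{equation}

The next lemma says that an almost optimal chain cannot stay close to $\gamma^-$ for long without meeting it.

\begin{lemma}\label{l:slender}
Let $\rho\ge1$ and $R=K^{10}\rho^{3/2}$, and let $[s,s+R]\subset(0,n)$.
Set $t_j=s+jR/K^4$ for $0\le j\le K^4$.
The following event is overwhelming.
Every chain $\pi$ in the square such that
\[
|\pi|\ge L-\sqrt\rho\qquad\text{and}\qquad|\pi(t_j)-\gamma^-(t_j)|\le\rho\ \text{ for all }j
\]
shares with $\gamma^-$ a point of $\Pi$ whose height is in $[s,s+R]$.
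\end{lemma}

\paragraph{The profile along a line.}
For $t\in(0,n)$ and $x\in[0,n]$, set
\[
f_t(x)=L([0,x]\times[0,t]),\qquad g_t(x)=L([x,n]\times[t,n]),\qquad h_t=f_t+g_t.
\]
We use these functions only for deterministic $t$, so we may assume that no point of $\Pi$ has height $t$.
Then $\max h_t=L$, and $h_t(\pi(t))\ge|\pi|$ for every chain $\pi$.
Let $M_t$ be the set of maximizers of $h_t$, which is closed, and let
\[
W_t=\max M_t-\min M_t .
\]
If $x\in M_t$, then optimal chains for $f_t(x)$ and $g_t(x)$ together form a geodesic. Thus, on $\Omega$,
\begin{equation}\label{e:argmax}
\text{every $x\in M_t$ is within $2K^6$ of $\gamma(t)$ for some geodesic $\gamma$.}
\end{equation}
Finally, let $I_t=\{x\in[0,n]:|x-t|\le3Kn^{2/3}\}$.

\begin{lemma}\label{l:increments}
There exists $A=A(\epsilon)$ such that each of the following events is overwhelming.
\begin{enumerate}
\item For a given $t\in[n/3,n)$: all $x\le y$ in $I_t$ with $y-x\le n^{2/3}$ satisfy
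\[
|f_t(y)-f_t(x)-(y-x)|\le K^3\sqrt{1+y-x}.
\]
For a given $t\in(0,2n/3]$: the same statement with $-g_t$ in place of $f_t$.
\item For given $t\in[n/3,2n/3]$ and $1\le w\le n^{2/3}/K^5$: for every integer $z$ with $|z-t|\le2Kn^{2/3}$, there is $v\in\{4^iw:0\le i\le\log_4K\}$ such that, for all $y\in[0,3v]$,
\[
|f_t(z+y)-f_t(z)-y|\le A\sqrt v\qquad\text{and}\qquad|g_t(z+y)-g_t(z)+y|\le A\sqrt v.
\]
\end{enumerate}
\end{lemma}

The lower bounds rely on the fact that $A$ in Item 2 is a constant and not a power of $K$.

\subsection{Raising the profile}

Fix $t\in(0,n)$.
Let $\Pi_t^+$ be the set of points above height $t$, and let $U$ be the set of jumps of $f_t$, so that $f_t(x)=|U\cap[0,x]|$.
Consider two subintervals of $[0,n]$ of the same length $v$,
\[
J_-=(x-v,x]\qquad\text{and}\qquad J_+=(x',x'+v],\qquad\text{with }x\le x'.
\]
A \emph{move} removes a uniformly chosen element of $U\cap J_+$ and adds a uniform point of $J_-$.
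It raises $f_t$ and $h_t$ by one on an interval that contains $[x,x']$ and is contained in $(x-v,x'+v)$.
It leaves them unchanged elsewhere.
Let $U^{(k)}$ be the result of $k$ successive moves.
We say that $U$ is \emph{$\Delta$-balanced} if $|U\cap J_-|$ and $|U\cap J_+|$ are both within $\Delta$ of $v$.

\begin{lemma}\label{l:move}
If $\Delta+k\le v/2$, then for every measurable set $F$,
\[
\P\big[U\text{ is $\Delta$-balanced and }(U^{(k)},\Pi_t^+)\in F\big]\le e^{4k(\Delta+k)/v}\,\P\big[(U,\Pi_t^+)\in F\big].
\]
\end{lemma}

\begin{proof}
Condition on $\Pi_t^+$.
The remaining $m=N-|\Pi_t^+|$ points are independent and uniform in $[0,n]\times[0,t]$.
They define a uniform permutation of size $m$, independent of their ordered abscissas $x_1<\dots<x_m$.
Apply the Robinson--Schensted correspondence \cite[Chapter 1]{Romik}.
A given standard tableau of shape $\lambda$ is the recording tableau with probability $d_\lambda/m!$, where $d_\lambda$ is the number of standard tableaux of that shape.
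By Schensted's theorem, $x_i\in U$ if and only if $i$ is in the first row of the recording tableau.

Replace each entry $i$ of the recording tableau by $x_i$.
We get a filling of a Young diagram by numbers in $[0,n]$ that increases along rows and columns, and whose first row is $U$.
On the set of all such fillings of shape $\lambda$, its density is the constant $d_\lambda/n^m$.
So $U=\{u_1<\dots<u_j\}$ has density
\[
p(U)=n^{-m}\sum_{\lambda\vdash m,\ \lambda_1=j}d_\lambda\,V_\lambda(u_1,\dots,u_j),
\]
where $V_\lambda$ is the volume of the set of admissible fillings of the other rows.
The reference measure $dU$ is the sum over $j$ of the Lebesgue measures on $\{0<u_1<\dots<u_j<n\}$.
The first row enters $V_\lambda$ only through the constraints that the $i$-th entry of the second row exceeds $u_i$.
Hence $p$ is non-increasing in each $u_i$.
A move does not increase any $u_i$, and therefore
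\begin{equation}\label{e:monotone}
p(U^{(k)})\ge p(U).
\end{equation}

Let $S_{a,b}$ be the set of $U$ with $a$ elements in $J_-$ and $b$ elements in $J_+$.
Fix the elements outside $J_-\cup J_+$.
The restriction of $dU$ to $S_{a,b}$ is then $v^{a+b}/(a!\,b!)$ times the law of independent uniform points, $a$ in $J_-$ and $b$ in $J_+$.
Its image under $k\le b$ moves is thus $r_{a,b}$ times the restriction of $dU$ to $S_{a+k,b-k}$, where
\[
r_{a,b}=\frac{(a+k)!\,(b-k)!}{a!\,b!}.
\]
With \eqref{e:monotone}, this gives
\[
\P\big[U\in S_{a,b},\ (U^{(k)},\Pi_t^+)\in F\big]\le r_{a,b}\,\P\big[U\in S_{a+k,b-k},\ (U,\Pi_t^+)\in F\big].
\]
If $a$ and $b$ are within $\Delta$ of $v$, then $b\ge k$ and
\[
r_{a,b}\le\Big(\frac{v+\Delta+k}{v-\Delta-k}\Big)^k\le e^{4k(\Delta+k)/v}.
\]
Summing over these $a$ and $b$ proves the lemma.
\end{proof}

\begin{prop}\label{p:near}
Let $H\ge0$ be an integer, let $1\le w\le n^{2/3}$ and let $2w\le t\le n-2w$. Then
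\[
\P\big[\text{there are a geodesic $\gamma$ and $y$ with }|y-\gamma(t)|\ge w\text{ and }h_t(y)\ge L-H\big]\le\frac{K^4(H+1)}{\sqrt w}.
\]
\end{prop}

\begin{proof}
The bound is trivial if $w<K^8$, so assume $w\ge K^8$.
By a half-turn of the square, we may also assume $t\ge n/2$.
Let $E$ be the intersection of the event in the statement with $\Omega$ and with the event for $f_t$ in Item 1 of Lemma \ref{l:increments}.

Set $v=w/2$.
For $x\in v\Z$ such that the window $O_x=(x-v,x+2v)$ is contained in $I_t$, define
\[
G_x=\max_{[0,n]}h_t-\max_{[0,n]\setminus O_x}h_t .
\]
This is a function of $(U,\Pi_t^+)$.
If $G_x\ge1$, then $O_x$ contains $\min M_t$.
So at most three of the $G_x$ are non-zero.

Assume that $E$ occurs, with $\gamma$ and $y$ as in the statement, and choose $x\in v\Z$ with $\gamma(t)\in[x,x+v]$.
By Lemma \ref{l:regular}, $\gamma(t)\in[w,n-w]$ and $|\gamma(t)-t|\le Kn^{2/3}$, so $O_x\subset I_t$.
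Take $J_-=(x-v,x]$ and $J_+=(x+v,x+2v]$.
Then $U$ is $\Delta$-balanced with $\Delta=2K^3\sqrt v$.
After $k$ moves, the maximum of the profile is $L+k$.
Its maximum outside $O_x$ has not changed, and it lies in $[L-H,L]$ because $y\notin O_x$.
The new value of $G_x$ is therefore in $[k,k+H]$.

For $1\le k\le k_0:=\lfloor\sqrt v/K^3\rfloor$, Lemma \ref{l:move} applies and gives
\[
\P[E]\le e^{12}\sum_x\P\big[k\le G_x\le k+H\big].
\]
Summing over $k$, we get
\[
k_0\,\P[E]\le e^{12}(H+1)\sum_x\P[G_x\ge1]\le3e^{12}(H+1).
\]
The probability in the statement is thus at most $CK^3(H+1)/\sqrt w+O(n^{-19})$.
\end{proof}

\subsection{Proof of the upper bounds}

\begin{prop}\label{p:upper}
For $K^{20}\le r\le n$, the expected number of bubbles of duration at least $r$ is at most $K^{12}nr^{-4/3}$.
\end{prop}

\begin{proof}
Set $R=r/4$ and define $\rho$ by $R=K^{10}\rho^{3/2}$.
A span of length at least $4R$ contains an interval $[s,s+R]\subset[R,n-R]$ with $s\in R\Z$.
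Distinct bubbles give distinct values of $s$, and there are at most $n/R$ possible values.

Fix such an $s$, and suppose that $[s,s+R]$ lies in a span and that the event of Lemma \ref{l:slender} occurs.
Taking $\pi=\gamma^+$ in that lemma, we see that $|\gamma^+(t_j)-\gamma^-(t_j)|>\rho$ for some $j$.
Apply Proposition \ref{p:near} at each height $t_j$, with $H=0$ and $w=\rho$.
The probability that $[s,s+R]$ lies in a span is then at most
\[
(K^4+1)K^4\rho^{-1/2}+O(n^{-19})\le CK^{34/3}R^{-1/3}.
\]
It remains to sum over $s$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{t:max} and \ref{t:count}]
We use \eqref{e:duration} on $\Omega$ and the bound $\cN(r)\le N$ off $\Omega$.
Proposition \ref{p:upper} gives
\begin{equation}\label{e:first-moment}
\E[\cN(r)]\le K^{13}nr^{-4/3}\qquad\text{for }3K^{20}\le r\le3n.
\end{equation}
For $r=N^\alpha$ we have $nr^{-4/3}=N^{1/2-4\alpha/3}$.
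Since $\epsilon$ is arbitrary, Markov's inequality yields the upper bounds in both items of Theorem \ref{t:count} and in Item 2 of Theorem \ref{t:max}.

We turn to $D_N$.
By Proposition \ref{p:upper}, with probability tending to one, $\Omega$ occurs and all durations are at most $\ell=K^{10}n^{3/4}$.
Let $p\ne p'$ be points of the same rank on two geodesics.
Their heights lie in one span, and the two geodesics agree at the bottom of this span.
As $p$ and $p'$ do not form a chain, Item 1 of Lemma \ref{l:regular} gives
\[
|p_1-p_1'|\le|(p_1-p_2)-(p_1'-p_2')|\le2K\ell^{2/3}\le K^8\sqrt n.
\]
By the Chernoff bound for binomial variables, with probability tending to one,
\begin{equation}\label{e:strips}
\text{every vertical strip of the square of width $a\ge1$ contains between $na/2$ and $2na$ points.}
\end{equation}
Hence $D_N\le2K^8n^{3/2}=2K^8N^{3/4}$.
\end{proof}

\subsection{Proof of Corollary \ref{c:overlap}}

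\begin{proof}
The pieces of a geodesic in different bubbles can be chosen freely, so they are independent under the uniform measure on $\cI$.
Given $\sigma$, the variable $Lq$ is thus a constant plus one independent term for each bubble.
Each term lies between $0$ and the length of its bubble.
On $\Omega$ we have $n\le L\le3n$.
The bubbles of length less than $3K^{20}$ contribute at most $3K^{20}L$ to the sum of the squared lengths.
Grouping the others dyadically and using \eqref{e:first-moment}, we get
\[
\E[\Var(q\mid\sigma)]\le\P[\Omega^c]+\frac1{n^2}\Big(9K^{20}n+\sum_r4r^2K^{13}nr^{-4/3}\Big)\le CK^{13}n^{-1/3},
\]
where $r$ ranges over the numbers $3K^{20}2^i\le3n$ with $i\ge0$.
\end{proof}

\section{Proof of the lower bounds in Theorems \ref{t:max} and \ref{t:count}}

\subsection{Creating a tie}

Let $K^{20}\le w\le n^{2/3}/K^{30}$. Set
\[
\rho=K^{20}w,\qquad R=K^{10}\rho^{3/2}=K^{40}w^{3/2},\qquad\cT=R\Z\cap[n/3,n/2].
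\]
As $R\le n/K^5$, we have $|\cT|\ge n/(7R)$.
Call $t\in\cT$ \emph{wide} if $W_t\ge w$, and let $Z$ be the number of wide heights.

\begin{prop}\label{p:lower}
For every integer $m\ge0$,
\[
\Big(\P[Z\le m]-\frac5K\Big)\frac{n}{K^{42}w^2}\le\E\big[\min(Z,m+1)\big].
\]
\end{prop}

\begin{proof}
For $t\in\cT$, consider the event
\[
F_t=\{t\text{ is wide, and at most $m$ heights $t'\in\cT$ with $t'>t$ are wide}\}.
\]
Exactly $\min(Z,m+1)$ of these events occur.
It is therefore enough to prove, for each $t\in\cT$, that
\begin{equation}\label{e:goal}
\P[Z\le m]-\frac5K\le K\sqrt w\ \P[F_t].
\end{equation}

Fix $t\in\cT$. We first express $F_t$ in terms of $(U,\Pi_t^+)$.
Say that a chain \emph{passes} $(x,t')$ if its points below height $t'$ have abscissa at most $x$ and its other points have abscissa at least $x$.
For $t'>t$,
\begin{equation}\label{e:later}
h_{t'}(x)=\max\big\{f_t(y)+|\pi|:\ 0\le y\le x,\ \pi\text{ a chain in }[y,n]\times[t,n]\text{ that passes }(x,t')\big\}.
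\end{equation}
When $U$ is modified, we define $h_{t'}$ by this formula, and we define $M_{t'}$, $W_{t'}$ and $F_t$ accordingly.
The identity $\max h_{t'}=\max h_t$ remains true.

Set $H=\lfloor K\sqrt w\rfloor$.
Let $\Omega_t$ be the intersection of $\Omega$, of the events in Lemma \ref{l:increments} for $t$ and $w$, and of the event
\begin{equation}\label{e:meet}
\{\text{every chain of size at least $L-H$ shares with $\gamma^-$ a point with height in }[t,t+R]\}.
\end{equation}

\begin{claim}\label{c:good}
We have $\P[\Omega_t^c]\le5/K$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:good}]
Apply Proposition \ref{p:near}, with $\rho$ in place of $w$, at each of the heights $t_j=t+jR/K^4$ for $0\le j\le K^4$.
Outside an event of probability at most
\[
(K^4+1)\frac{K^4(H+1)}{K^{10}\sqrt w}\le\frac4K,
\]
every chain $\pi$ of size at least $L-H$ satisfies $|\pi(t_j)-\gamma^-(t_j)|\le\rho$ for all $j$.
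Since $H\le\sqrt\rho$, the event of Lemma \ref{l:slender} then implies \eqref{e:meet}.
This last event and the other events that define $\Omega_t$ are overwhelming.
\end{proof}

Assume now that $\Omega_t$ occurs and that $Z\le m$.
Let $x_*=\min M_t$ and $z=\lceil x_*\rceil$.
By \eqref{e:argmax}, $|z-t|\le2Kn^{2/3}$.
By Item 1 of Lemma \ref{l:increments},
\[
h_t(z)\ge f_t(x_*)+g_t(z)\ge L-1-2K^3\ge L-\sqrt w .
\]
Let $v$ be the smallest scale given for $z$ by Item 2 of that lemma, and take
\[
J_-=(z+v,z+2v],\qquad J_+=(z+2v,z+3v].
\]
Then $U$ is $2A\sqrt v$-balanced, and
\[
h_t(z+2v)\ge L-(2A+1)\sqrt v.
\]
Each move raises $h_t$ by exactly one at $z+2v$, by at most one elsewhere, and not at all outside $[z+v,z+3v]$.
Let $k\ge0$ be the first number of moves after which the maximum of the profile over $[z+v,z+3v]$ equals $L$.
Then
\begin{equation}\label{e:steps}
k\le(2A+1)\sqrt v\le H.
\end{equation}
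We use a bar for quantities computed from $(U^{(k)},\Pi_t^+)$.

\begin{claim}\label{c:image}
The pair $(U^{(k)},\Pi_t^+)$ belongs to $F_t$, and $\lceil\min\overline M_t\rceil=z$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:image}]
By the choice of $k$, we have $\max\overline h_t=L$ and $\min\overline M_t=x_*$.
Moreover $\overline M_t$ meets $[z+v,z+3v]$, so $\overline W_t\ge v\ge w$.
As $Z\le m$, it remains to show that
\[
\overline M_{t'}\subset M_{t'}\qquad\text{for all $t'\in\cT$ with }t'>t.
\]

Let $x\in\overline M_{t'}$.
Take $y$ and $\pi$ as in \eqref{e:later}, with $\overline f_t(y)+|\pi|=L$.
By \eqref{e:steps}, $f_t(y)+|\pi|\ge L-H$.
So, in the original configuration, $\pi$ is the part above height $t$ of a chain of size at least $L-H$.
By \eqref{e:meet} and since $t'\ge t+R$, the chains $\pi$ and $\gamma^-$ share a point $p$ below height $t'$.

Let $a$ and $b$ be the numbers of points after $p$ on $\pi$ and on $\gamma^-$ respectively.
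Following $\pi$ up to $p$ and then $\gamma^-$ shows that $g_t(y)\ge|\pi|-a+b$.
Hence $L\ge\overline h_t(y)\ge L-a+b$, that is, $a\ge b$.
Now follow $\gamma^-$ up to $p$ and then $\pi$.
This is a chain of the original configuration, it has $L-b+a\ge L$ points, and it passes $(x,t')$.
Thus $x\in M_{t'}$.
\end{proof}

We now take a union bound over the possible values of $z$, $v$ and $k\le(2A+1)\sqrt v$.
For each triple we apply Lemma \ref{l:move} to the event $F_t\cap\{\lceil\min M_t\rceil=z\}$, with $\Delta=2A\sqrt v$.
The exponential factor in that lemma is bounded in terms of $A$, and these events are disjoint as $z$ varies.
By Claim \ref{c:image},
\[
\P[\Omega_t,\ Z\le m]\le C\sum_v\ \sum_{k\le(2A+1)\sqrt v}\ \sum_z\P\big[F_t,\ \lceil\min M_t\rceil=z\big]\le C\sqrt{Kw}\ \P[F_t].
\]
Together with Claim \ref{c:good}, this proves \eqref{e:goal}.
\end{proof}

Assume that $\Omega$ occurs and that $t$ is wide.
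By \eqref{e:argmax}, there are geodesics $\gamma,\gamma'$ such that
\begin{equation}\label{e:apart}
\gamma'(t)-\gamma(t)\ge w-4K^6\ge w/2.
\end{equation}
So $t$ lies in a span, at the bottom of which $\gamma$ and $\gamma'$ agree.
If the duration were less than $(w/K^2)^{3/2}$, Item 1 of Lemma \ref{l:regular} would give $\gamma'(t)-\gamma(t)\le2w/K$.
Hence, on $\Omega$,
\begin{equation}\label{e:wide-long}
\text{every wide height lies in the span of a bubble of duration at least }(w/K^2)^{3/2}.
\end{equation}

\subsection{Proof of the lower bounds in Theorem \ref{t:count}}

Set
\[
r=N^\alpha,\qquad w=K^2r^{2/3},\qquad\mu=nr^{-4/3}=N^{1/2-4\alpha/3}.
\]
We take $\epsilon$ small enough, depending on $\alpha$, that $K^{20}\le w\le n^{2/3}/K^{30}$.
Then $R=K^{43}r$, and Proposition \ref{p:lower} reads
\begin{equation}\label{e:mu}
\Big(\P[Z\le m]-\frac5K\Big)\frac{\mu}{K^{46}}\le\E\big[\min(Z,m+1)\big].
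\end{equation}
By \eqref{e:wide-long} and \eqref{e:duration}, on $\Omega$ every wide height lies in the span of a bubble of length at least $r$.

\begin{proof}[Proof of the lower bound in Item 1]
Since $\alpha<3/8$, we may assume that $\mu\ge K^{47}$.
With $m=\lfloor\mu/K^{47}\rfloor$, inequality \eqref{e:mu} gives $\P[Z\le m]\le7/K$.
So $Z\ge\mu/K^{47}$ with probability tending to one.

We must check that these wide heights do not belong to only a few bubbles.
Let $r'=K^{60}r$.
A span of length $\ell$ contains at most $1+\ell/R$ elements of $\cT$.
By Proposition \ref{p:upper}, the expected number of elements of $\cT$ in spans of length at least $r'$ is at most
\[
\sum_{i\ge0}\frac{2^{i+2}r'}{R}\,K^{12}n(2^ir')^{-4/3}\le\frac{C\mu}{K^{51}}.
\]
By Markov's inequality, with probability tending to one, at least $\mu/(2K^{47})$ wide heights lie in shorter spans.
Each such span contains at most $1+K^{17}$ of them.
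Hence $\cN(r)\ge\mu/K^{65}$, and $\epsilon$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of the lower bound in Item 2]
Here $n^{-1/3}\le\mu\le1$.
With $m=0$, inequality \eqref{e:mu} becomes
\[
\Big(1-\P[Z\ge1]-\frac5K\Big)\frac\mu{K^{46}}\le\P[Z\ge1].
\]
Thus $\P[Z\ge1]\ge\mu/K^{47}$, and
\[
\P[B_N\ge r]\ge\P[Z\ge1]-\P[\Omega^c]\ge\mu/K^{48}.\qedhere
\]
\end{proof}

\subsection{Proof of the lower bounds in Theorem \ref{t:max}}

\begin{proof}
The lower bound on $B_N$ follows from Item 1 of Theorem \ref{t:count}.

For $D_N$, apply Proposition \ref{p:lower} with $w=\sqrt n/K^{22}$ and $m=0$.
It gives $\P[Z=0]\le6/K$.
So, with probability tending to one, $\Omega$ and \eqref{e:strips} hold, and there are $t\in[n/3,n/2]$ and geodesics $\gamma,\gamma'$ satisfying \eqref{e:apart}.
Let $p$ be the last point of $\gamma$ below height $t$, and let $p'$ be the point of $\gamma'$ with the same rank.
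We have $|p_2-t|\le K^6$ and $|p_1-\gamma(t)|\le2K^6$.

Suppose that $|p_1-p_1'|\le w/8$.
Both points are within $Kn^{2/3}$ of the diagonal, so both have height at least $n/4$.
The rank of $p$ is $L([0,p_1]\times[0,p_2])$.
By \eqref{e:amgm} and \eqref{e:rect}, it equals $p_1+p_2+O(K^2n^{1/3})$, and the analogous formula holds for $p'$.
The two ranks are equal and $K^2n^{1/3}=o(w)$, so $|p_2'-t|\le w/8+o(w)$.
Item 1 of Lemma \ref{l:regular} then gives $|\gamma'(t)-p_1'|\le w/8+o(w)$.
Therefore $\gamma'(t)-\gamma(t)\le w/4+o(w)$, which contradicts \eqref{e:apart}.

Thus $|p_1-p_1'|>w/8$. By \eqref{e:strips}, $D_N\ge nw/16-1\ge N^{3/4}/K^{23}$.
\end{proof}

\appendix

\section{Proof of Lemmas \ref{l:rect} and \ref{l:regular}}

\begin{proof}[Proof of Lemma \ref{l:rect}]
There are $O(n^8)$ rectangles in $[-2n,3n]^2$ with corners in $n^{-1}\Z^2$.
To those of area at least one, apply \eqref{e:tail} with $\theta=K/4$.
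Each of the others contains more than $K/4$ points with probability at most $e^{-cK}$.
Any rectangle in $[-n,2n]^2$ lies between two such rectangles, the inner one possibly empty, whose areas differ by $O(1)$.
The lemma follows from a union bound and the monotonicity of $L(Q)$ in $Q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:regular}]
The points of $\gamma$ with height in $[s,t]$ form a longest chain in the rectangle $[\gamma(s),\gamma(t)]\times[s,t]$.
We first show that the increment $a$ of $\gamma$ over any dyadic subinterval of $[0,n]$ of length $b\ge K^2$ satisfies
\begin{equation}\label{e:dyadic}
|a-b|\le40\sqrt K\,b^{2/3}.
\end{equation}
This is true for $[0,n]$.
Assume it for some interval of length $b\ge K^2$, so that $b/2\le a\le2b$.
Let $a/2\pm\delta$ be the increments over its two halves.
The number of points of $\gamma$ over the interval is at most the sum of the numbers over the halves.
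By \eqref{e:rect},
\[
\sqrt{ab}\,\Big(2-\sqrt{1+2\delta/a}-\sqrt{1-2\delta/a}\Big)\le5Kb^{1/3}.
\]
Since $\sqrt{1+z}+\sqrt{1-z}\le2-z^2/4$, the left side is at least $\delta^2/(3b)$.
So $|\delta|\le4\sqrt Kb^{2/3}$.
As $20+4\le40\cdot2^{-2/3}$, both halves satisfy \eqref{e:dyadic}, which completes the induction.

Let $b_0\in[K^2,2K^2)$ be of the form $n2^{-i}$.
The interval $[s,t]$ splits into dyadic intervals of length at least $b_0$, at most two of each length, and at most two end pieces.
Each end piece lies in a dyadic interval of length $b_0$.
By \eqref{e:dyadic} and the monotonicity of $\gamma$,
\[
|\gamma(t)-\gamma(s)-(t-s)|\le C\sqrt K\ell^{2/3}+8K^2\le K\ell^{2/3}.
\]
This is Item 1.
If $t-s\ge K^6$, it gives $\gamma(t)-\gamma(s)=(1+o(1))(t-s)$.
By \eqref{e:rect}, the number of points in Item 2 is then $(2+o(1))(t-s)$.
\end{proof}

\section{Proof of Lemma \ref{l:slender}}

We work under $\Po$.
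Set $m=K^4$ and $\ell=R/m=K^6\rho^{3/2}$.
Call an increasing sequence $\gamma$ of points of the square \emph{regular} if its curve satisfies Item 1 of Lemma \ref{l:regular}.
For a deterministic regular $\gamma$, let $E_\gamma$ be the event that there are $x_0\le\dots\le x_m$, with $|x_j-\gamma(t_j)|\le\rho$ for all $j$, such that
\[
\sum_{j=0}^{m-1}L\big([x_j,x_{j+1}]\times[t_j,t_{j+1}]\big)\ge(x_m-x_0)+R-5K^2R^{1/3}.
\]
This event is increasing in $\Pi$.

\begin{claim}\label{c:tube}
Uniformly in regular $\gamma$, we have $\Po[E_\gamma]\le Ce^{-cK}$.
\end{claim}

\begin{proof}
Let $u_j=(\gamma(t_j),t_j)$ and $d=(\rho^{3/2},\rho^{3/2})$.
Let $Q_j$ be the rectangle with corners $u_j-d$ and $u_{j+1}+d$.
Its area is $s_j^2$ with $s_j=(1+o(1))\ell$.
Set $X_j=L(Q_j)-2s_j$.

Assume that $E_\gamma$ and the event of Lemma \ref{l:rect} occur.
The rectangle $Q_j$ contains three rectangles placed corner to corner, which join $u_j-d$, $(x_j,t_j)$, $(x_{j+1},t_{j+1})$ and $u_{j+1}+d$ in this order.
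Their half-perimeters add up to that of $Q_j$, which is at least $2s_j$.
By \eqref{e:amgm} and \eqref{e:rect}, the first and the last each contain a chain whose size is at least the half-perimeter minus $3K\sqrt\rho$.
Concatenating chains, we get
\[
L\big([x_j,x_{j+1}]\times[t_j,t_{j+1}]\big)-(x_{j+1}-x_j)-\ell\le X_j+6K\sqrt\rho .
\]
Therefore
\begin{equation}\label{e:sumX}
\sum_{j=0}^{m-1}X_j\ge-5K^2R^{1/3}-6mK\sqrt\rho=-\big(5K^{-2/3}+6K^{-1}\big)\,m\ell^{1/3}.
\end{equation}
By \eqref{e:tail} and \eqref{e:mean}, the variables $X_j/\ell^{1/3}$ have uniformly exponential tails and mean at most $-c$.
Those with $j$ of a given parity are independent, because the corresponding rectangles are disjoint.
Bernstein's inequality, applied to each parity class, shows that \eqref{e:sumX} has probability at most $Ce^{-cm}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:slender}]
Assume that $\Omega$ occurs, so that $\gamma^-$ is regular.
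Let $\pi$ be a chain that satisfies the two conditions of the lemma but shares no point with $\gamma^-$ at heights in $[s,s+R]$.
Set $x_j=\pi(t_j)$.
Then $|x_m-x_0-R|\le2KR^{2/3}$.
Since $|\pi|\ge L-\sqrt\rho$, the number of points of $\pi$ with height in $[s,s+R]$ is at least
\[
L\big([x_0,x_m]\times[s,s+R]\big)-\sqrt\rho\ \ge\ (x_m-x_0)+R-5K^2R^{1/3},
\]
by \eqref{e:amgm} and \eqref{e:rect}.
None of these points is on $\gamma^-$.
So the configuration $\Pi\setminus\gamma^-$ belongs to $E_{\gamma^-}$.

For a deterministic $\gamma$, let $E'_\gamma$ be the event that $\gamma$ is the leftmost geodesic of $\Pi\cup\gamma$.
This event is decreasing in $\Pi$.
Let $d\gamma$ be the sum over $k$ of the Lebesgue measures on increasing sequences of $k$ points of the square.
The multivariate Mecke formula \cite[Chapter 4]{LP} gives $\int\Po[E'_\gamma]\,d\gamma=1$, as well as the equality below.
The first inequality is the Harris inequality for Poisson processes \cite[Chapter 20]{LP}, and the second uses Claim \ref{c:tube}:
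\begin{align*}
\Po\big[\gamma^-\text{ is regular and }\Pi\setminus\gamma^-\in E_{\gamma^-}\big]
&=\int_{\text{regular}}\Po[E_\gamma\cap E'_\gamma]\,d\gamma\\
&\le\int_{\text{regular}}\Po[E_\gamma]\,\Po[E'_\gamma]\,d\gamma\le Ce^{-cK}.
\end{align*}
As $\Omega$ is overwhelming, the lemma follows.
\end{proof}

\section{Proof of Lemma \ref{l:increments}}

We work under $\Po$ and use the stationary Hammersley process.
Fix $t$ and $\lambda>0$.
Let $S$ and $S'$ be Poisson counting processes of rates $\lambda$ and $1/\lambda$, independent of each other and of $\Pi$.
Set
\[
\Phi^{\mathrm h}(x)=\max_{0\le z\le x}\big\{S(z)+L([z,x]\times[0,t])\big\},\qquad
\Phi^{\mathrm v}(x)=\max_{0\le z\le t}\big\{S'(z)+L([0,x]\times[z,t])\big\},
\]
and $\Phi=\max(\Phi^{\mathrm h},\Phi^{\mathrm v})$.
We need two known facts.
\begin{itemize}
\item The process $x\mapsto\Phi(x)-\Phi(0)$ is a Poisson process of rate $\lambda$ \cite{CG}.
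\item Let $x\le y$. If $\Phi^{\mathrm h}(x)>\Phi^{\mathrm v}(x)$, then $f_t(y)-f_t(x)\le\Phi(y)-\Phi(x)$.
If $\Phi^{\mathrm v}(y)>\Phi^{\mathrm h}(y)$, then $f_t(y)-f_t(x)\ge\Phi(y)-\Phi(x)$ \cite[Lemma 1]{CP}.
\end{itemize}
Let $\eta=K^2n^{-1/3}$.

\begin{claim}\label{c:sandwich}
Let $t\in[n/3,n)$.
With probability at least $1-Ce^{-cK}$, all increments of $f_t$ over subintervals of $I_t$ lie between those of two Poisson processes of rates $1/(1+\eta)$ and $1+\eta$.
\end{claim}

\begin{proof}
Take $\lambda=1+\eta$.
With probability at least $1-Ce^{-cK}$, the event $\Omega$ occurs, and $S(z)$ and $S'(z)$ are within $K(1+\sqrt z)$ of their means for all $z\le n$.
Let $x\in I_t$.
Then $x\ge n/4$ and $\sqrt{x/t}=1+o(\eta)$.
Using $2\sqrt{x(t-z)}\le2\sqrt{xt}-z\sqrt{x/t}$, we get
\[
\Phi^{\mathrm v}(x)\le2\sqrt{xt}+\max_{z\ge0}\big(K\sqrt z-\eta z/2\big)+CKn^{1/3}\le2\sqrt{xt}+CKn^{1/3}.
\]
On the other hand, the choice $z=\eta x$ gives
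\[
\Phi^{\mathrm h}(x)\ge(1+\eta)\eta x+2\sqrt{(1-\eta)xt}-CK^2n^{1/3}=2\sqrt{xt}+\big(\tfrac34+o(1)\big)\eta^2x-CK^2n^{1/3}.
\]
Since $\eta^2x\ge K^4n^{1/3}/4$, we have $\Phi^{\mathrm h}>\Phi^{\mathrm v}$ throughout $I_t$.
For $\lambda=1/(1+\eta)$, the same computation with the axes exchanged gives $\Phi^{\mathrm v}>\Phi^{\mathrm h}$ throughout $I_t$.
The claim follows from the two facts above.
\end{proof}

By a half-turn of the square, the claim also holds for $-g_t$ when $t\in(0,2n/3]$.

\begin{proof}[Proof of Lemma \ref{l:increments}]
With probability at least $1-Ce^{-cK}$, the increments of the Poisson processes in Claim \ref{c:sandwich} over all $[x,y]\subset[0,n]$ are within $K\sqrt{1+y-x}$ of their means.
Their rates are within $\eta$ of one, and $\eta(y-x)\le K^2\sqrt{y-x}$ when $y-x\le n^{2/3}$.
This proves Item 1.

For Item 2, fix $z$.
There are four Poisson processes, two for $f_t$ and two for $-g_t$.
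For one of them, let $X(y)$ be its centered increment over $[z,z+y]$.
Set $m=\lfloor\log_4K\rfloor$, $v_i=4^iw$, and
\[
\xi_0=v_0^{-1/2}\sup_{0\le y\le4v_0}|X(y)|,\qquad
\xi_i=v_i^{-1/2}\sup_{v_i\le y\le4v_i}|X(y)-X(v_i)|\quad(1\le i\le m).
\]
These variables are independent, and $\E^\circ[e^{\xi_i}]\le C$ by Doob's inequality.
As $m+1\ge\epsilon\log_4n$, we can choose $A'=A'(\epsilon)$ such that
\[
\Po\Big[\sum_{i=0}^m\xi_i>A'(m+1)\Big]\le(Ce^{-A'})^{m+1}\le n^{-21}.
\]
Outside this event,
\[
\sum_{i=0}^mv_i^{-1/2}\sup_{0\le y\le4v_i}|X(y)|\le\sum_{i=0}^m\sum_{j=0}^i2^{j-i}\xi_j\le2A'(m+1).
\]
With probability $1-O(n^{-20})$, this holds for every $z$ and for all four processes.
Adding the four inequalities, we find for each $z$ a scale $v=v_i$ such that all four processes satisfy $|X(y)|\le8A'\sqrt v$ on $[0,4v]$.
Finally $v\le Kw\le\eta^{-2}$, so that $3\eta v\le3\sqrt v$ and $[z,z+3v]\subset I_t$.
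Item 2 follows from Claim \ref{c:sandwich}, with $A=8A'+3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDJ} J.~Baik, P.~Deift and K.~Johansson.
On the distribution of the length of the longest increasing subsequence of random permutations.
\emph{J. Amer. Math. Soc.} 12 (1999), 1119--1178.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly.
Last passage percolation with a defect line and the solution of the slow bond problem.
arXiv:1408.3464.

\bibitem{Bhatia} M.~Bhatia.
A non-trivial dynamics on the directed landscape.
arXiv:2609.35124.

\bibitem{CG} E.~Cator and P.~Groeneboom.
Hammersley's process with sources and sinks.
\emph{Ann. Probab.} 33 (2005), 879--903.

\bibitem{CP} E.~Cator and L.~P.~R.~Pimentel.
On the local fluctuations of last-passage percolation models.
\emph{Stochastic Process. Appl.} 125 (2015), 538--551. arXiv:1311.1349.

\bibitem{CH} I.~Corwin and A.~Hammond.
Brownian Gibbs property for Airy line ensembles.
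\emph{Invent. Math.} 195 (2014), 441--508.

\bibitem{DV} D.~Dauvergne and B.~Vir\'ag.
The scaling limit of the longest increasing subsequence.
arXiv:2104.08210.

\bibitem{DGJ} O.~Durieu, J.-B.~Gou\'er\'e and A.~Jacquet.
Disjoint finite geodesics in first-passage percolation.
arXiv preprint, 2024.

\bibitem{GH} S.~Ganguly and A.~Hammond.
The geometry of near ground states in Gaussian polymer models.
arXiv:2010.05836.

\bibitem{HS} A.~Hammond and S.~Sarkar.
Modulus of continuity for polymer fluctuations and weight profiles in Poissonian last passage percolation.
\emph{Electron. J. Probab.} 25 (2020).

\bibitem{Johansson} K.~Johansson.
Transversal fluctuations for increasing subsequences on the plane.
\emph{Probab. Theory Related Fields} 116 (2000), 445--456.

\bibitem{KSH} P.~Krabbe, H.~Schawe and A.~K.~Hartmann.
Replica symmetry breaking for Ulam's problem.
arXiv:2208.14955.

\bibitem{LP} G.~Last and M.~Penrose.
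\emph{Lectures on the Poisson Process}.
Cambridge University Press, 2017.

\bibitem{LMV} J.~Lember, H.~Matzinger and A.~Vollmer.
Optimal alignments of longest common subsequences and their path properties.
\emph{Bernoulli} 20 (2014), 1292--1343.

\bibitem{LM} M.~L\"owe and F.~Merkl.
Moderate deviations for longest increasing subsequences: the upper tail.
\emph{Comm. Pure Appl. Math.} 54 (2001), 1488--1520.

\bibitem{LMR} M.~L\"owe, F.~Merkl and S.~Rolles.
Moderate deviations for longest increasing subsequences: the lower tail.
\emph{J. Theoret. Probab.} 15 (2002), 1031--1047.

\bibitem{PS} M.~Pr\"ahofer and H.~Spohn.
Scale invariance of the PNG droplet and the Airy process.
\emph{J. Stat. Phys.} 108 (2002), 1071--1106.

\bibitem{Romik} D.~Romik.
\emph{The Surprising Mathematics of Longest Increasing Subsequences}.
Cambridge University Press, 2015.

\end{thebibliography}

\end{document}
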